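\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled]{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Search}{\textsc{Search}}
\newcommand{\Eq}{\mathrm{Eq}}

\title{Exact Girth in Truly Sublinear Rounds in the CONGEST Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The girth of a graph is the length of its shortest cycle. Computing it is the undirected unweighted case of the Minimum Weight Cycle problem (MWC). In the CONGEST model, exact MWC takes $\tilde\Theta(n)$ rounds on $n$-vertex graphs that are directed or weighted. For girth, the bounds have stood at $O(n)$ and $\tilde\Omega(\sqrt n)$ since 2012, up to logarithmic factors. Polynomial improvements were known only for approximation or for constant girth.

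We give a deterministic algorithm that computes the girth exactly in $O(n^{1-\delta}+D)$ rounds, where $D$ is the diameter and $\delta>0$ is a small absolute constant. The algorithm deletes a few vertices so that no ball grows much faster than the Moore bound allows in a regular graph. It then reduces the problem to counting triangles inside an expander. We count these triangles with a linear code, under which each vertex receives polynomially less data than under the usual partition of the input.
\end{abstract}

\section{Introduction}

We study the exact computation of a shortest cycle in the distributed CONGEST model. The Minimum Weight Cycle problem (MWC) has four variants, according to whether the graph is directed and whether it is weighted.

For directed graphs and for undirected weighted graphs, the exact problem is settled up to polylogarithmic factors. It can be solved in $\tilde O(n)$ rounds through all pairs shortest paths (APSP)~\cite{BN19}, and $\tilde\Omega(n)$ rounds are needed even for a $(2-\epsilon)$-approximation~\cite{MR24}.\footnote{The notation $\tilde O,\tilde\Omega,\tilde\Theta$ hides polylogarithmic factors.}

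For undirected unweighted graphs, the answer is the \emph{girth} $g$. Holzer and Wattenhofer~\cite{HW12} compute it in $O(n)$ rounds, and Frischknecht, Holzer and Wattenhofer~\cite{FHW12} prove an $\tilde\Omega(\sqrt n)$ lower bound. Censor-Hillel et al.~\cite{CFG20} give an $\tilde O(\min\{g\cdot n^{1-1/\Theta(g)},n\})$-round algorithm, whose polynomial saving disappears as soon as $g$ grows with $n$. Manoharan and Ramachandran~\cite{MR24} obtain a $(2-1/g)$-approximation in $\tilde O(\sqrt n+D)$ rounds, and point to the exact problem as a longstanding open question.

We show that exact girth is truly sublinear: it can be computed in $O(n^{1-\delta}+D)$ rounds for a constant $\delta>0$ that does not depend on $g$. Table~\ref{tab} places this among the known bounds.

\begin{table}[t]
\centering
\caption{Exact MWC in CONGEST. Here $\delta>0$ is an absolute constant.}\label{tab}
\smallskip
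\begin{tabular}{|l||c|c||l|c|}\hline
\textbf{Problem}&\textbf{Lower Bound}&\textbf{Ref.}&\textbf{Upper Bound}&\textbf{Ref.}\\\hline\hline
\emph{Directed or weighted}&$\tilde\Omega(n)$&\cite{MR24}&$\tilde O(n)$&\cite{BN19}\\\hline
\emph{Undirected unweighted}&$\tilde\Omega(\sqrt n)$&\cite{FHW12}&$O(n)$&\cite{HW12}\\
\emph{(girth)}&&&$\tilde O(\min\{g\,n^{1-1/\Theta(g)},n\})$&\cite{CFG20}\\
&&&$O(n^{1-\delta}+D)$&Thm~\ref{thm:main}\\\hline
\end{tabular}
\end{table}

\subsection{Preliminaries}\label{sec:prelim}

\noindent\textbf{The CONGEST Model.}
The network is a connected simple graph $G=(V,E)$ with $n$ vertices, $m$ edges and diameter $D$~\cite{Pel00}. We identify $V$ with $[n]=\{0,\dots,n-1\}$. A vertex initially knows $n$, its identifier and those of its neighbors. In each synchronous round it may compute without limit and send one \emph{word} of $O(\log n)$ bits over each incident edge. We assume that $n$ is sufficiently large. Logarithms are to base $2$, and a forest has girth $\infty$.

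\medskip\noindent\textbf{Paths.}
An \emph{$\ell$-path} is a simple path with $\ell$ edges and a chosen direction. A walk is \emph{non-backtracking} if it never uses the same edge twice in a row. Such a walk contains a cycle if it repeats a vertex. In a graph of girth greater than $2k$, every non-backtracking walk with at most $k$ edges is a path and is determined by its endpoints.

Suppose each vertex starts at most $Z$ paths of each length less than $\ell$. Then all vertices can learn their paths of length at most $\ell$ in $O(\ell^2Z)$ rounds, by passing their lists to their neighbors one length at a time.

\begin{fact}[Moore bound, see~\cite{AHL02}]\label{f:moore}
A graph with $x$ vertices and girth greater than $2k$ has at most $2x^{1+1/k}$ edges.
\end{fact}

\noindent\textbf{Searching from a set.}
The procedure $\Search(S,h)$ builds a BFS tree of depth $h$ from each $s\in S$, and neighbors then exchange their distances and parents. For each edge $xy$ that joins two vertices of the tree of $s$ but is not a tree edge, the value $d(s,x)+d(s,y)+1$ is recorded. This takes $O(|S|+h)$ rounds deterministically~\cite{LPP19}.

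Every recorded value is at least the girth, since $xy$ closes a cycle in the tree. A cycle of length at most $h$ through $s$ contains a non-tree edge, and the value recorded there is at most the length of that cycle.

\medskip\noindent\textbf{Expanders.}
The next fact combines the decomposition and routing theorems of Chang and Saranurak with the diameter bound $O(\phi^{-1}\log n)$ for graphs of conductance $\phi$.

\begin{fact}[Theorems 1.1 and 1.2 of~\cite{CS20}]\label{f:exp}
There is an absolute constant $c_0\ge1$ such that the following holds for every $0<\epsilon<1$, with $R=\epsilon^{-c_0}n^{o(1)}$. A deterministic $R$-round algorithm finds vertex-disjoint connected subgraphs, called \emph{clusters}, that have diameter at most $R$ and contain all but at most $\epsilon m$ edges. Let $X$ be a cluster and $\Lambda\ge1$. If each vertex $v$ of $X$ is the source and the destination of at most $\Lambda\deg_X(v)$ words, then these words can be delivered deterministically within $X$ in $O(\Lambda R)$ rounds.
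\end{fact}

We call the edges outside the clusters \emph{leftover} edges. Using a BFS tree, a cluster can count and consecutively renumber its vertices in $O(R)$ rounds, placing any marked subset first.

\subsection{Our Results}

\subsubsection{Exact Girth}

\begin{theorem}\label{thm:main}
There is an absolute constant $\delta>0$ for which the following tasks have deterministic CONGEST algorithms in undirected unweighted graphs.
\begin{enumerate}[label=\Alph*.]
\item Every vertex learns the girth in $O(n^{1-\delta}+D)$ rounds.
\item For any given $h$, the network decides in $O(n^{1-\delta}+h)$ rounds whether it has a cycle of length at most $h$. That is, some vertex answers yes if and only if such a cycle exists.
\item The edges of a shortest cycle, if one exists, are marked in $\tilde O(n^{1-\delta}+D)$ rounds.
\end{enumerate}
\end{theorem}

Our proof gives a value of $\delta$ below $10^{-6}$ and very large hidden constants. The theorem rules out a near-linear lower bound, but it does not determine the right exponent.

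\subsubsection{Subroutines}

The algorithm rests on two subroutines. The first forces the balls of an irregular high-girth graph to grow at about the rate of a regular one.

\begin{theorem}\label{thm:prune}
Let $H$ be an $n$-vertex network of girth greater than $2k$, and let $Q\ge1$. In $O(k^2\log n)$ rounds we can deterministically find a set $S$ of $O(k^{5/2}n/Q)$ vertices such that, for every $1\le\ell\le k$, each vertex of $H-S$ lies on at most $Q^3n^{\ell/k}$ of the $\ell$-paths of $H-S$.
\end{theorem}

The second runs on $N$ machines that can all communicate with each other. A \emph{step of load $\Lambda$} is an exchange in which each machine sends and receives at most $\Lambda$ words. A cluster on $N$ vertices can simulate such a step in $O(\Lambda R)$ rounds.

\begin{theorem}\label{thm:tri}
Let $\Delta=\lceil N^{2/3+0.001}\rceil$. Suppose each machine $u\in[N]$ holds sets $E_1(u),E_2(u),E_3(u)\subseteq[N]$, each of size at most $\Delta$. Call $(u_1,u_2,u_3)$ a \emph{triangle} if $u_2\in E_1(u_1)$, $u_3\in E_2(u_2)$ and $u_1\in E_3(u_3)$. The triangles can be counted deterministically in $O(\log N)$ steps of load $O(N^{0.999})$.
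\end{theorem}

\subsection{Significance of our Results}

For unbounded girth, the fastest known exact method has been to compute all distances. For several neighboring problems this is essentially unavoidable. On networks of small diameter, $\tilde\Omega(n)$ rounds are needed for directed or weighted MWC~\cite{MR24}, for the diameter~\cite{FHW12}, and for detecting a cycle of a given odd length at least $5$~\cite{DKO14}. Theorem~\ref{thm:main} separates girth from all of these by a polynomial factor. In particular, girth is the only one of the four exact MWC variants that is truly sublinear.

Part B has one exponent for all $h$, whereas the exponents of earlier algorithms for short cycles tend to $1$ as the length grows. No assumption on the structure of the graph is needed. The algorithm is fast even on graphs close to the Moore bound, where a search from a single vertex sees almost the whole graph before it closes a cycle.

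\subsection{Techniques}

\paragraph{Reduction to Expanders.}
We treat constant girth separately. Once the girth exceeds a large constant, the graph has only $O(n^{1+\eta})$ edges for a small $\eta>0$. An expander decomposition then leaves so few edges that we can search from all of them. It remains to find the girth of a cluster. Its $N$ vertices can communicate freely, but each can receive only $N^{1-\Omega(1)}$ words, too few to learn the cluster.

\paragraph{From Cycles to Triangles.}
We cut a cycle of length $g$ into three arcs. In a regular graph of girth $g$, a vertex starts at most about $N^{2/3}$ paths of length $g/3$. So we seek a triangle in three relations with about $N^{5/3}$ pairs each. An irregular graph can have many more such paths, and Theorem~\ref{thm:prune} repairs this by deleting vertices from which we can afford to search. Its proof counts non-backtracking walks, as in the Moore bound of Alon, Hoory and Linial~\cite{AHL02}.

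\paragraph{Coded Triangle Counting.}
The standard partition method~\cite{DLP12} splits the vertices into $N^{1/3}$ groups and gives each machine one triple of groups. Its load is $N^{5/3}/N^{2/3}=N$, so it gains nothing. Distributed dense matrix multiplication~\cite{CKK19} also has load at least $N$.

The limit of partitioning is that $s$ blocks from each relation form at most $s^{3/2}$ compatible triples. We give a machine $s$ \emph{linear combinations} of blocks from each relation instead, arranged so that it can evaluate a counting polynomial on $s^2$ useful triples. Interpolation removes the unwanted terms, at a cost smaller than this gain.

Several ingredients here have precedents. Recovering a value of a polynomial from its values on a curve goes back to Beaver and Feigenbaum~\cite{BF90}. It underlies Lagrange coded computing~\cite{Yu19} and, with roots of unity, the work of Cook and Mertz~\cite{CM24}. Superimposing differently oriented matrix products is the idea of Pan's trilinear aggregation~\cite{Pan78}. The pattern in which we superimpose them is a power of the properly $3$-edge-colored $K_4$, which appears in the multijoints example of Yu and Zhao~\cite{YZ23}.

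\subsection{Prior Work}

\paragraph{Sequential Girth.}
The BFS method above is due to Itai and Rodeh~\cite{IR78}, who compute the girth in $O(mn)$ time. Alman and Vassilevska Williams~\cite{AV26} recently obtained a polynomial speedup for triangle problems in sparse lopsided graphs. Our instances are balanced and our cost is communication, and we do not use their algorithm.

\paragraph{Distributed Girth.}
The closest work is the parameterized exact algorithm of~\cite{CFG20}. Chebolu et al.~\cite{Che26} recently studied barriers to obtaining exact answers from nearest-source estimators. An $\tilde O(\sqrt n+D)$ bound has been reported for the quantum CONGEST model~\cite{Sen26}.

\paragraph{Distributed Approximate MWC.}
Following~\cite{PRT12,MR24}, Chechik, Lifshitz and Mukhtar~\cite{CLM26} gave an $f$-approximation of girth in $\tilde O(n^{1/f}+D)$ rounds for constant integers $f>2$. They also improved the bounds for directed and weighted graphs. Chang et al.~\cite{CCD26} obtained a tradeoff for undirected weighted graphs that is tight at certain ratios under the Erd\H os girth conjecture.

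\paragraph{Fixed-Length Cycle Detection.}
Expander decompositions were used for triangles in~\cite{CPSZ21} and for larger subgraphs in~\cite{EFFKO19}, and we follow that framework. For even cycles of constant length we use the following result.

\begin{fact}[Theorem 1 of~\cite{FLMT}]\label{f:even}
For every fixed $k\ge2$, a deterministic $O(n^{1-1/k})$-round CONGEST algorithm makes some vertex answer yes if and only if $G$ contains a cycle of length $2k$.
\end{fact}

\section{Counting Triangles with Sublinear Load}

This section proves Theorem~\ref{thm:tri}. We give the algebraic identity first, then a balanced coloring, and then the algorithm.

\subsection{A Coded Evaluation Identity}

Let $d,L,t,M$ be positive integers with $M>Ld$. Let $\F$ be a field with a primitive $M$-th root of unity $\zeta$. Let $K=\{0,\alpha,\beta,\gamma\}$ be the group $\Z_2^2$, so any two of $\alpha,\beta,\gamma$ add up to the third. Let $U$ be a set of $Lt$ \emph{levels}, divided into parts $U_1,\dots,U_t$ of size $L$.

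Let $\Y$ be the set of arrays $y\in\Z_M^{U\times K}$ in which the sum $\sum_{\kappa\in K}y(u,\kappa)$ depends only on the part containing $u$. Then $|\Y|=M^{3Lt+t}$. For $\lambda\in K^U$ and $\kappa\in K$, define
\[
y[\lambda+\kappa]=\bigl(y(u,\lambda_u+\kappa)\bigr)_{u\in U}\in\Z_M^U,
\qquad
\chi_\lambda(y)=\zeta^{\sum_{u\in U}y(u,\lambda_u)}.
\]
Suppose we are given vectors $A^\lambda_{i,j},B^\lambda_{j,k},C^\lambda_{k,i}\in\F^w$ for all $\lambda\in K^U$ and $i,j,k\in\Z_M^U$. The \emph{coded vectors} of $y$ are
\begin{align*}
\hat A_\lambda(y)&=\sum_{\mu\in\lambda+\{0,\alpha\}^U}\chi_\mu(y)\,A^\mu_{y[\mu+\beta],\,y[\mu+\gamma]},\\
\hat B_\lambda(y)&=\sum_{\mu\in\lambda+\{0,\beta\}^U}\chi_\mu(y)\,B^\mu_{y[\mu+\gamma],\,y[\mu+\alpha]},\\
\hat C_\lambda(y)&=\sum_{\mu\in\lambda+\{0,\gamma\}^U}\chi_\mu(y)\,C^\mu_{y[\mu+\alpha],\,y[\mu+\beta]}.
\end{align*}
Each of these depends on $\lambda$ only through a coset of a subgroup of index $2^{Lt}$. So $y$ has only $3\cdot2^{Lt}$ coded vectors, although there are $4^{Lt}$ values of $\lambda$.

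\begin{lemma}\label{lem:id}
For every polynomial $\Phi:(\F^w)^3\to\F$ of total degree at most $d$,
\begin{equation}\label{eq:id}
\sum_{\lambda\in K^U}\ \sum_{i,j,k\in\Z_M^U}\Phi\bigl(A^\lambda_{i,j},B^\lambda_{j,k},C^\lambda_{k,i}\bigr)
=\frac1{M^t}\sum_{y\in\Y}\ \sum_{\lambda\in K^U}
\Phi\Bigl(\frac{\hat A_\lambda(y)}{\chi_\lambda(y)},\frac{\hat B_\lambda(y)}{\chi_\lambda(y)},\frac{\hat C_\lambda(y)}{\chi_\lambda(y)}\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Fix $\lambda,i,j,k$, and consider the arrays $y\in\Y$ with
\[
y[\lambda+\beta]=i,\qquad y[\lambda+\gamma]=j,\qquad y[\lambda+\alpha]=k.
\]
These conditions fix three of the four entries at each level. The arrays are therefore parameterized by their sums $\sigma=(\sigma_1,\dots,\sigma_t)\in\Z_M^t$, with
\[
y(u,\lambda_u)=\sigma_\tau-i_u-j_u-k_u\qquad(u\in U_\tau).
\]
Put $z_\tau=\zeta^{-\sigma_\tau}$.

Take a term $\mu\in\lambda+\{0,\alpha\}^U$ of $\hat A_\lambda(y)$. At every level, $\{\mu_u+\beta,\mu_u+\gamma\}=\{\lambda_u+\beta,\lambda_u+\gamma\}$. So the indices $y[\mu+\beta]$ and $y[\mu+\gamma]$ use only fixed entries of $y$, and the vector in this term does not depend on $\sigma$. Its coefficient satisfies
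\[
\frac{\chi_\mu(y)}{\chi_\lambda(y)}=\prod_{u:\,\mu_u\ne\lambda_u}\zeta^{\,y(u,\mu_u)-y(u,\lambda_u)}
=c_\mu\prod_{\tau=1}^t z_\tau^{\,|\{u\in U_\tau:\ \mu_u\ne\lambda_u\}|},
\]
where $c_\mu$ does not depend on $\sigma$ and $c_\lambda=1$. All exponents are at most $L$, and they are all zero only for $\mu=\lambda$.

Thus $\hat A_\lambda(y)/\chi_\lambda(y)$ is a polynomial in $z_1,\dots,z_t$, of degree at most $L$ in each variable, with constant term $A^\lambda_{i,j}$. The same argument applies to $\hat B_\lambda$ and $\hat C_\lambda$, with constant terms $B^\lambda_{j,k}$ and $C^\lambda_{k,i}$.

The summand on the right of~\eqref{eq:id} is therefore a polynomial of degree at most $Ld<M$ in each $z_\tau$, with constant term $\Phi(A^\lambda_{i,j},B^\lambda_{j,k},C^\lambda_{k,i})$. As $\sigma$ ranges over $\Z_M^t$, the $z_\tau$ range independently over the $M$-th roots of unity. Averaging over $\sigma$ leaves exactly the constant term. For fixed $\lambda$, each $y\in\Y$ arises from exactly one triple $(i,j,k)$, so summing over $\lambda,i,j,k$ gives~\eqref{eq:id}.
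\end{proof}

\subsection{Balanced Coloring}

Machines can add up one value each, and all learn the sum, in $O(1)$ steps of load $O(\sqrt N)$ using a tree of depth two. We use this to choose a coloring from small, almost independent families, in the manner of~\cite{NN93}.

\begin{lemma}\label{lem:color}
Let $q\le\Delta$ be a power of two. In $O(\log N)$ steps of load $\tilde O(\sqrt N)$, all machines can learn a coloring of $[N]$ with $q$ colors that has the following property. For each color $I$ and each $i\in\{1,2,3\}$, the sets $E_i(u)$ of the machines $u$ of color $I$ contain a total of $O(N^{1.0004}\Delta/q^2)$ elements of any given color, counted with multiplicity.
\end{lemma}

\begin{proof}
Let $f=10^4$. There is a list $\mathcal F$ of $O(\log^3N)$ maps $[N]\to\{0,1\}$ such that, for every $f$-element subset of $[N]$, at most a fraction $(1+1/\log N)2^{1-f}$ of the maps are constant on it. A random list has this property by a Chernoff bound and a union bound over the at most $N^f$ subsets. All machines locally compute the lexicographically first such list.

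Consider the $3N$ sets $E_i(u)$, together with $\lceil N/\Delta\rceil$ intervals of size at most $\Delta$ that partition $[N]$. Assign each interval to a different machine. For a coloring, let $\Psi$ be the number of monochromatic $f$-element subsets, summed over all these sets. Start with one color, so that $\Psi\le4N\Delta^f/f!$.

We double the number of colors $\log q$ times. Each time, the machines compute the value of $\Psi$ obtained by refining the coloring with each map in $\mathcal F$, and they choose the smallest. By averaging, the new value is at most $(1+1/\log N)2^{1-f}$ times the old one. At the end,
\[
\Psi\le 11Nq\,(\Delta/q)^f/f!\,.
\]
If one of the sets has $x\ge f$ elements of the same color, then $(x-f)^f/f!\le\binom xf\le\Psi$. So each set has at most
\[
z=f+(11Nq)^{1/f}\Delta/q=O(N^{0.0002}\Delta/q)
\]
elements of each color. Applying this to the intervals shows that at most $\lceil N/\Delta\rceil z$ machines have color $I$. The required total is thus at most $\lceil N/\Delta\rceil z^2=O(N^{1.0004}\Delta/q^2)$.
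\end{proof}

\subsection{The Counting Algorithm}

\paragraph{Parameters.}
Set $d=6000$, $L=150$ and $M=2^{20}>Ld$. Let $t$ be the largest integer with $|\Y|=2^{9020t}\le N$. We may assume $t\ge1$, and we have $|\Y|=\Theta(N)$. Put
\[
r=2^{100t},\qquad q=rM^{Lt}=\Theta(N^{3100/9020}),\qquad s=2^{Lt}=\Theta(N^{150/9020}).
\]
Since $r^3=4^{Lt}$, we can fix a bijection between $K^U$ and $[r]^3$. We identify the $q$ colors of Lemma~\ref{lem:color} with $[r]\times\Z_M^U$.

Let $\F$ be the splitting field of $x^M-1$ over a prime field of order between $N^3$ and $2N^3$. As $M$ is constant, an element of $\F$ takes $O(\log N)$ bits. The number of triangles is determined by its value in $\F$.

\paragraph{Blocks as Vectors.}
For colors $I,J$, the \emph{$(I,J)$-block of $E_i$} is the set of pairs $(u,v)$ with $v\in E_i(u)$, where $u$ has color $I$ and $v$ has color $J$. There are $3q^2$ blocks. By Lemma~\ref{lem:color}, each has at most $b$ pairs, for a fixed $b=\Theta(N^{1.0004}\Delta/q^2)$.

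Write each element of $[N]$ with $1000$ digits in base $\nu=\lceil N^{0.001}\rceil$. Its \emph{code} is the list of the $1000$ standard basis vectors of $\F^\nu$ indexed by these digits. For two lists $x,x'$ of $1000$ vectors, let
\[
\Eq(x,x')=\prod_{j=1}^{1000}\langle x_j,x'_j\rangle .
\]
This polynomial has degree $2000$. It equals $1$ on two equal codes, and it equals $0$ on two different codes or when either argument is zero.

The \emph{vector} of a block has $b$ slots. Each pair $(u,v)$ in the block fills one slot with the codes of $u$ and $v$, and unused slots are zero. The length of this vector is
\[
w=2000\,b\nu=\Theta(N^{1.0014}\Delta/q^2).
\]
Its exponent is $1.0024+\frac23-\frac{6200}{9020}$, which lies between $0.9817$ and $0.9818$. Hence
\begin{equation}\label{eq:sizes}
q^2=O(N^{0.688}),\qquad N/w=O(N^{0.019}),\qquad sw=O(N^{0.999}).
\end{equation}
Define
\[
\Phi(A,B,C)=\sum \Eq(x_1',x_2)\,\Eq(x_2',x_3)\,\Eq(x_3',x_1),
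\]
where the sum is over all slots $(x_1,x_1')$ of $A$, $(x_2,x_2')$ of $B$ and $(x_3,x_3')$ of $C$. This polynomial has degree $d$. On three block vectors, it counts the triangles that take one pair from each block.

Finally, suppose $\lambda\in K^U$ corresponds to $(\rho_1,\rho_2,\rho_3)\in[r]^3$. Given $i,j,k\in\Z_M^U$, consider the colors $I_1=(\rho_1,i)$, $I_2=(\rho_2,j)$ and $I_3=(\rho_3,k)$. Let $A^\lambda_{i,j}$, $B^\lambda_{j,k}$ and $C^\lambda_{k,i}$ be the vectors of the $(I_1,I_2)$-block of $E_1$, the $(I_2,I_3)$-block of $E_2$ and the $(I_3,I_1)$-block of $E_3$, respectively.

\begin{algorithm}[t]
\caption{Triangle Counting on $N$ Machines}\label{alg:tri}
\begin{algorithmic}[1]
\Require Each machine $u$ holds $E_1(u),E_2(u),E_3(u)$.
\Ensure The number of triangles.
\State Compute the coloring of Lemma~\ref{lem:color}.
\State Assign the $3q^2$ blocks to distinct machines. Send each pair to the machine of its block, which forms the block vector.\label{l:block}
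\State Form $w$ disjoint teams of $\lfloor N/w\rfloor$ machines. For each $\xi\in[w]$, send coordinate $\xi$ of every block vector to the first member of team $\xi$, which forwards these values to the whole team.\label{l:team}
\State Assign the arrays $y\in\Y$ to distinct machines. Each team divides $\Y$ evenly among its members. The member of team $\xi$ that is responsible for $y$ computes coordinate $\xi$ of the $3s$ coded vectors of $y$, and sends these values to the machine of $y$.\label{l:code}
\State The machine of $y$ evaluates the inner sum on the right of~\eqref{eq:id}. Add up the results and divide by $M^t$.\label{l:sum}
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:tri}]
We run Algorithm~\ref{alg:tri}.

\smallskip\noindent\textbf{Correctness:}
As $(\lambda,i,j,k)$ varies, $(I_1,I_2,I_3)$ runs through every triple of colors exactly once. So the left side of~\eqref{eq:id} is the number of triangles. Coordinate $\xi$ of a coded vector is a fixed linear combination of the $\xi$-th coordinates of the block vectors, so line~\ref{l:code} can be carried out. Line~\ref{l:sum} computes the right side of~\eqref{eq:id}.

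\smallskip\noindent\textbf{Load:}
In line~\ref{l:block}, a machine sends at most $3\Delta$ pairs and receives at most $b\le w$. In line~\ref{l:team}, the machine of a block sends $w$ values. The first member of a team receives $3q^2$ values and forwards at most $3q^2N/w$.

In line~\ref{l:code}, a team member is responsible for $\lceil|\Y|/\lfloor N/w\rfloor\rceil=O(w)$ arrays, so it sends $O(sw)$ values. The machine of $y$ receives $3sw$ values. By~\eqref{eq:sizes}, all these loads are $O(N^{0.999})$. The coloring takes $O(\log N)$ steps, and the other lines take $O(1)$.
\end{proof}

\section{Pruning a High-Girth Graph}

This section proves Theorem~\ref{thm:prune}. We first show that a high-girth graph can have many short paths only if some vertex lies on a large share of them.

\begin{lemma}\label{lem:paths}
Let $H$ have at most $n$ vertices and girth greater than $2k$, and let $1\le\ell\le k$. If every vertex lies on at most $\theta$ of the $\ell$-paths of $H$, then the number $W$ of $\ell$-paths satisfies
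\[
W\le8n\cdot\max\bigl\{\theta^{2/3},\ (\ell\,\theta\,n^{\ell/k})^{1/2}\bigr\}.
\]
\end{lemma}

\begin{proof}
Assume $W>0$ and put $\rho=W/(8n)$. Call $x$ \emph{popular for $v$} if at least $\rho$ of the $\ell$-paths starting at $v$ contain $x$. Each $x$ is popular for at most $\theta/\rho$ vertices.

Call an $\ell$-path \emph{bad} if some vertex is popular for both of its endpoints. An $\ell$-path is determined by its endpoints, so there are at most $n(\theta/\rho)^2$ bad paths. If at least $W/2=4n\rho$ paths are bad, then $\rho\le\theta^{2/3}$ and we are done. So assume that fewer than $W/2$ are bad.

\smallskip\noindent\emph{A family of paths.}
Discard the bad paths. While some vertex starts at least one but fewer than $2\rho$ of the remaining paths, discard these paths and their reversals. Each vertex triggers this at most once, so this loop discards fewer than $4n\rho=W/2$ paths. We are left with a nonempty family $\mathcal P$ that is closed under reversal. Every endpoint of a path in $\mathcal P$ starts at least $2\rho$ paths of $\mathcal P$, and in particular is popular for itself.

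Let $P\in\mathcal P$ run from $u$ to $v$. Suppose a vertex $x$ of $P$ is popular for $v$. There is only one path of length at most $k$ from $v$ to $x$, so all vertices of $P$ after $x$ are also popular for $v$. Thus the vertices of $P$ that are popular for $v$ form a nonempty suffix of $P$. Likewise, those popular for $u$ form a nonempty prefix. The prefix and the suffix are disjoint because $P$ is not bad.

Let $y$ be the last vertex of $P$ that is not popular for $v$. A \emph{successor} of $P$ is a path of $\mathcal P$ that starts at $v$ and avoids $y$. Fewer than $\rho$ of the $\ell$-paths from $v$ contain $y$, so $P$ has at least $\rho$ successors.

\smallskip\noindent\emph{Chains.}
Fix $P_1\in\mathcal P$ and $j\ge2$. There are at least $\rho^{j-1}$ chains $P_1,\dots,P_j$ in which each path is a successor of the previous one. In such a chain, let $P_i$ run from $v_{i-1}$ to $v_i$.

For $1\le i<j$, let $x_i$ be the last vertex of the longest common prefix of $P_{i+1}$ and the reversal of $P_i$. By the definition of a successor, $x_i$ is popular for $v_i$. Also put $x_0=v_0$ and $x_j=v_j$. On $P_i$, the vertex $x_{i-1}$ lies in the popular prefix and $x_i$ lies in the popular suffix. So $P_i$ has a segment from $x_{i-1}$ to $x_i$, with between $1$ and $\ell$ edges. By the maximality in the choice of the $x_i$, these $j$ segments concatenate to a non-backtracking walk from $v_0$ with at most $j\ell$ edges.

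\smallskip\noindent\emph{Counting.}
There are at most $n^{\lceil j\ell/k\rceil}$ such walks, since a walk is determined by every $k$-th vertex together with its last vertex. Given the walk, the lengths of the first $j-1$ segments determine $x_1,\dots,x_{j-1}$. Given $x_i$, there are at most $\theta/\rho$ choices for $v_i$. The vertices $v_0,\dots,v_j$ determine the chain. Therefore
\[
\rho^{j-1}\le n^{\lceil j\ell/k\rceil}\,(\ell\theta/\rho)^{j-1}.
\]
Taking $(j-1)$-th roots and letting $j\to\infty$ gives $\rho^2\le\ell\,\theta\,n^{\ell/k}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prune}]
For each $\ell=1,\dots,k$ in turn, run phases $j=\lceil2\log n\rceil,\dots,1,0$. In phase $j$, delete every vertex that lies on more than $\theta_j=2^jQ^3n^{\ell/k}$ of the $\ell$-paths of the current graph. Let $S$ be the set of all deleted vertices.

\smallskip\noindent\textbf{Correctness:}
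Deletions create no paths, so phase $0$ establishes the required bound for $\ell$, and the bound persists. At the start of phase $j$, each vertex lies on at most $2\theta_j$ of the $\ell$-paths. This follows from the previous phase, or for the first phase from the fact that there are at most $n^2$ such paths. By Lemma~\ref{lem:paths}, the number of vertices deleted in phase $j$ is at most
\[
\frac{\ell+1}{\theta_j}\cdot8n\max\bigl\{(2\theta_j)^{2/3},(2\ell\,\theta_jn^{\ell/k})^{1/2}\bigr\}
=O\bigl(\ell^{3/2}\,2^{-j/3}\,n/Q\bigr).
\]
Summing over $j$ and $\ell$ gives $|S|=O(k^{5/2}n/Q)$.

\smallskip\noindent\textbf{Round Complexity:}
For an edge $vx$, let $f_i(v,x)$ be the number of $i$-paths that begin with $v,x$. Then $f_1(v,x)=1$, and $f_{i+1}(v,x)=\sum_{x'\ne v}f_i(x,x')$ for $i<k$, where $x'$ ranges over the neighbors of $x$. These numbers are at most $n$, and each value of $i$ takes one round. The number of $\ell$-paths through $v$ is
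\[
2\sum_xf_\ell(v,x)+\sum_{i=1}^{\ell-1}\ \sum_{x\ne x'}f_i(v,x)\,f_{\ell-i}(v,x'),
\]
where $x,x'$ range over the neighbors of $v$. So each phase takes $O(k)$ rounds.
\end{proof}

\section{Exact Girth}

Our algorithm tests the possible values of the girth one at a time. In this section, $g$ denotes the value being tested.

\begin{definition}
A \emph{$g$-test} for a network $H$ is an algorithm with a fixed round bound, in which a vertex may \emph{report} $g$. Whenever $H$ has girth at least $g$, some vertex must report $g$ if and only if the girth equals $g$.
\end{definition}

If the girth is less than $g$, a test may exceed its bounds on time or message size. In that case we cut it off and make no claim about its outcome. Either way, a report of $g$ is a valid upper bound on the girth. So tests can be run on a fixed schedule, with no global coordination between them.

Set $\eta=10^{-5}/c_0$ and $g_0=2\lceil1/\eta\rceil$. Algorithm~\ref{alg:girth} uses the tests of Section~\ref{sec:short} for $g\le g_0$, and those of Section~\ref{sec:long} for larger $g$.

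\begin{algorithm}[t]
\caption{Exact Girth up to a Bound $h$}\label{alg:girth}
\begin{algorithmic}[1]
\Require Undirected unweighted network $G$ and an integer $h$.
\Ensure No reported value is below the girth. If the girth is at most $h$, it is reported.
\State For $g=3,\dots,g_0$, run the $g$-test of Lemma~\ref{lem:short} in $G$.\label{l:short}
\State Apply Fact~\ref{f:exp} with $\epsilon=n^{-2\eta}$. Here $R=n^{0.00002+o(1)}$.\label{l:dec}
\State Let $S_0$ be the set of endpoints of leftover edges. Run $\Search(S_0,h)$ in $G$ for the time needed with $4n^{1-\eta}$ sources, and report the recorded values that exceed $g_0$.\label{l:left}
\ForAll{clusters $X$ in parallel}
\If{$X$ has fewer than $\sqrt n$ vertices}
\State Run $\Search(V(X),2R+1)$ in $X$ and report the recorded values.\label{l:small}
\Else
\State For $g=g_0+1,\dots,2R+1$, run the $g$-test of Lemma~\ref{lem:long} in $X$.\label{l:large}
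\EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

\subsection{Testing for Short Cycles}\label{sec:short}

A randomized bound of the following kind appears in~\cite{CFG20}. We need a deterministic one.

\begin{lemma}\label{lem:short}
For every fixed $g\ge3$, there is a deterministic $g$-test for $G$ that takes $O(n/Q)$ rounds, where $Q=n^{1/((2c_0+8)g)}$.
\end{lemma}

\begin{proof}
For even $g$ this follows from Fact~\ref{f:even}. Let $g=2k+1$, assume that the girth is at least $g$, and put $T=n^{1/k}/Q^2$.

Apply Fact~\ref{f:exp} to $G$ with $\epsilon=Q^{-2}$, so that in this proof $R=Q^{2c_0}n^{o(1)}$. Call a vertex \emph{strong} if it has degree at least $T$ in its cluster. Call a cluster \emph{large} if it has at least $T^k$ strong vertices. An edge of a large cluster is \emph{dense} if both its endpoints are strong. All other edges of $G$ are \emph{sparse}.

There are at most $5nT$ sparse edges. Indeed, at most $2nT$ edges are leftover, by Fact~\ref{f:moore}. At most $nT$ cluster edges have an endpoint that is not strong. A cluster with $x<T^k$ strong vertices has at most $2x^{1+1/k}\le2xT$ edges among them, which contributes at most $2nT$ in total.

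The test has four stages. A vertex reports $g$ if it records the value $g$ in a search or learns all edges of a cycle of length $g$.
\begin{enumerate}
\item Compute the set $S$ of Theorem~\ref{thm:prune}. Let $S'$ be the set of vertices with more than $TQ$ sparse edges, so $|S'|\le10n/Q$. Run $\Search(S\cup S',g)$.
\item In the graph of sparse edges with $S'$ removed, each vertex learns its paths of length at most $k+1$.
\item In $G-S$, each vertex $u$ learns its paths of length at most $k$. They form a tree $B_u$.
\item In each large cluster, number the strong vertices $0,\dots,p-1$. The \emph{owner} of a vertex $x\in[n]$ is strong vertex number $x\bmod p$. Each strong $u\notin S$ sends, for every $x\ne u$ in $B_u$, the edge from $x$ to its parent to the owner of $x$. Let $F_x$ be the set of distinct edges received for $x$.

Next put $b=\lfloor p^{1/g}\rfloor$, and assign the tuples in $[b]^g$ to distinct strong vertices. The owner of $x$ sends $F_x$ to the vertex of every tuple that contains $x\bmod b$.
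\end{enumerate}

\noindent\textbf{Correctness:}
Every report certifies a cycle of length at most $g$. Conversely, let $C$ be a cycle of length $g$.

\emph{Case 1: $C$ meets $S\cup S'$.} The search in stage 1 records $g$.

\emph{Case 2: $C$ avoids $S\cup S'$ and has only sparse edges.} Every vertex of $C$ learns all edges of $C$ in stage 2.

\emph{Case 3: $C$ avoids $S\cup S'$ and has a dense edge $uv$.} The cycle consists of $uv$ and two $k$-paths, one from $u$ and one from $v$. So $C\subseteq B_u\cup B_v$. In the cluster of $uv$, each of the $g$ edges of $C$ lies in some $F_x$, and hence the vertex of some tuple receives all of them.

\smallskip\noindent\textbf{Round Complexity:}
Recall that $k$ is a constant. Stage 1 takes $O(n/Q)$ rounds. Stage 2 takes $O((TQ)^k)=O(n/Q^k)$ rounds. Stage 3 takes $O(Q^3n^{1-1/k})=O(n/Q)$ rounds, by Theorem~\ref{thm:prune}.

In the first exchange of stage 4, a strong vertex sends at most $n$ edges and receives at most $p\lceil n/p\rceil\le2n$. For the second exchange, note that $|F_x|\le Q^3n^{1/k}$ by Theorem~\ref{thm:prune} with $\ell=1$. A strong vertex sends at most $\lceil n/p\rceil\,gb^{g-1}=O(n/b)$ of these sets and receives at most $g\lceil n/b\rceil$ of them.

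Since $p\ge T^k=n/Q^{2k}$, we have $b\ge n^{1/g}/(2Q)$. So in both exchanges each strong vertex sends and receives $O(Q^4n^{1+1/k-1/g})$ words. Its degree in the cluster is at least $T$. By Fact~\ref{f:exp}, stage 4 takes
\[
O(Q^6n^{1-1/g}R)=n^{1+o(1)}/Q^2=O(n/Q)
\]
rounds. The decomposition and the numbering take $O(R)$ rounds.
\end{proof}

\subsection{Testing for Long Cycles in a Cluster}\label{sec:long}

\begin{lemma}\label{lem:long}
Let $X$ be a cluster from Fact~\ref{f:exp} with $N\ge\sqrt n$ vertices, and let $g>g_0$. There is a deterministic $g$-test for $X$ that uses only edges of $X$ and takes $O(g^{5/2}n^{0.9999}+R\,n^{0.999}\log^4n)$ rounds.
\end{lemma}

\begin{proof}
Number the vertices of $X$ by $[N]$, and assume that $X$ has girth at least $g$. Apply Theorem~\ref{thm:prune} to $X$ with $k=\lfloor(g-1)/2\rfloor$ and $Q=N^{0.0001}$. Run $\Search(S,g)$ in $X$ from the resulting set $S$, and report $g$ if that value is recorded.

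Write $g=\ell_1+\ell_2+\ell_3$ with each $\ell_i\in\{\lfloor g/3\rfloor,\lceil g/3\rceil\}$. Since $g>2\cdot10^5$,
\[
\frac{\ell_i}{k}\le\frac{2(g+2)}{3(g-2)}\le\frac23+0.0001 .
\]
So for every $\ell\le\lceil g/3\rceil$, each vertex of $X-S$ starts at most $Q^3N^{2/3+0.0001}\le\Delta$ of the $\ell$-paths of $X-S$, where $\Delta$ is as in Theorem~\ref{thm:tri}. Let every vertex learn these paths.

We must prevent three paths from forming a triangle by retracing each other. For every choice of bit positions $b_1,b_2,b_3\in[\lceil\log N\rceil]$ and values $a_1,a_2,a_3\in\{0,1\}$, we form one instance of Theorem~\ref{thm:tri}, with subscripts read modulo $3$. Put $v$ in $E_i(u)$ if $X-S$ has an $\ell_i$-path from $u$ to $v$ such that
\begin{itemize}[nosep]
\item bit $b_i$ of the number of its second vertex equals $a_i$, and
\item bit $b_{i+1}$ of the number of its second-to-last vertex differs from $a_{i+1}$.
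\end{itemize}
For $u\in S$ the sets $E_i(u)$ are empty. Count the triangles, and report $g$ if some instance has one.

\smallskip\noindent\textbf{Correctness:}
A triangle $(u_1,u_2,u_3)$ gives three paths that form a closed walk of length $g$. The vertices just before and just after $u_i$ on this walk differ in bit $b_i$, so the walk is non-backtracking. It therefore contains a cycle of length at most $g$. Hence any report implies that the girth equals $g$.

Conversely, let $C$ be a cycle of length $g$ in $X$. If $C$ meets $S$, the search records $g$. Otherwise, cut $C$ at vertices $u_1,u_2,u_3$ into arcs of lengths $\ell_1,\ell_2,\ell_3$. Let $b_i$ be a bit in which the two neighbors of $u_i$ on $C$ differ, and let $a_i$ be its value at the neighbor that follows $u_i$. In that instance, $(u_1,u_2,u_3)$ is a triangle.

\smallskip\noindent\textbf{Round Complexity:}
Pruning takes $O(g^2\log n)$ rounds, the search takes $O(g^{5/2}N^{0.9999})$ rounds, and learning the paths takes $O(g^2\Delta)$ rounds. There are $O(\log^3N)$ instances. Each needs $O(\log N)$ steps, and a step takes $O(N^{0.999}R)$ rounds by Fact~\ref{f:exp}.
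\end{proof}

\subsection{Proof of the Main Theorem}

Set $\delta=1/((2c_0+8)g_0)$, and note that $\delta\le\eta\le10^{-5}$.

\begin{lemma}\label{lem:alg}
Algorithm~\ref{alg:girth} takes $O(n^{1-\delta}+h)$ rounds. Every reported value is at least the girth of $G$. If the girth is at most $h$, then some vertex reports it.
\end{lemma}

\begin{proof}
\textbf{Correctness:}
Let $g^*$ be the girth of $G$. Values reported in lines~\ref{l:short}, \ref{l:small} and~\ref{l:large} are upper bounds on the girth of $G$ or of a subgraph, so they are at least $g^*$.

Suppose $g^*\le g_0$. Then line~\ref{l:short} reports $g^*$, and line~\ref{l:left} reports only larger values.

Now suppose $g^*>g_0$. Fact~\ref{f:moore} gives $m\le2n^{1+\eta}$, so $|S_0|\le2\epsilon m\le4n^{1-\eta}$. The search in line~\ref{l:left} therefore finishes and records only values that are at least $g^*$. Assume $g^*\le h$, and let $C$ be a shortest cycle.

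\emph{Case 1: $C$ contains a leftover edge.} Then $C$ meets $S_0$, and line~\ref{l:left} reports $g^*$.

\emph{Case 2: $C$ contains no leftover edge.} Clusters are vertex-disjoint, so $C$ lies in a single cluster $X$, which has girth $g^*$. Since $X$ has diameter at most $R$, we have $g^*\le2R+1$. So line~\ref{l:small} or line~\ref{l:large} reports $g^*$.

\smallskip\noindent\textbf{Round Complexity:}
Line~\ref{l:short} runs a constant number of tests, each in $O(n^{1-\delta})$ rounds. Lines~\ref{l:dec}, \ref{l:left} and~\ref{l:small} take $O(R+n^{1-\eta}+h+\sqrt n)$ rounds in total. Different clusters use different edges, so line~\ref{l:large} takes
\[
O\bigl(R^{7/2}n^{0.9999}+R^2n^{0.999}\log^4n\bigr)=n^{0.99997+o(1)}=O(n^{1-\delta})
\]
rounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{[A.]}
Build a BFS tree of $G$ and announce its depth $D'\le D$ to all vertices. If $G$ has a cycle, its girth is at most $2D'+1$. Run Algorithm~\ref{alg:girth} with $h=2D'+1$. Then compute and announce the smallest reported value over the tree in $O(D)$ rounds. If nothing is reported, the girth is $\infty$.

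\smallskip\noindent\textbf{[B.]}
Run Algorithm~\ref{alg:girth}. A vertex answers yes if it reports a value at most $h$.

\smallskip\noindent\textbf{[C.]}
Compute the girth $g^*$ by part A, and suppose it is finite. For $x\in[n]$, form a graph $G_x$ as follows. Keep every edge whose endpoints both have identifiers at most $x$. Among the other edges, subdivide those of the BFS tree once and delete the rest.

The graph $G_x$ is connected, with fewer than $2n$ vertices and diameter $O(D)$. After numbering the new vertices along the tree, $G$ can simulate $G_x$ with constant overhead. A cycle of $G_x$ that uses a subdivided edge is longer than $g^*$. So $G_x$ has girth $g^*$ if and only if some shortest cycle of $G$ has all its identifiers at most $x$.

Binary search with $O(\log n)$ calls to part A finds the least such $x$, and this vertex lies on a shortest cycle. Then $\Search(\{x\},g^*)$ records $g^*$ at some edge. Choose one such edge in $O(D)$ rounds. Together with the tree paths from its endpoints to $x$, it forms a shortest cycle, which we mark by following parent pointers.
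\end{proof}

\section{Conclusion and Open Problems}

We have shown that the girth of a network can be computed exactly and deterministically in $O(n^{1-\delta}+D)$ rounds. The main remaining question is the true exponent, which now lies between $1/2$ and $1-\delta$. We have not optimized $\delta$, but the saving from Lemma~\ref{lem:id} is small, and approaching $\sqrt n$ appears to need a different idea.

Our exponent for detecting a cycle of length \emph{at most} $h$ does not depend on $h$. Is the same possible for cycles of length \emph{exactly} $2k$, where the best bound is $O(n^{1-1/k})$~\cite{FLMT}? Lemma~\ref{lem:paths} does not apply there, since the graph may have shorter cycles.

Finally, Theorem~\ref{thm:tri} saves communication at the expense of local computation. It gives no faster sequential algorithm for the girth of sparse graphs, and it would be interesting to know whether a version of it does.

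\end{document}
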